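# Streaming Edge Coloring with Nearly Optimal Palette Size in Random Order, and a Multi-Pass Lower Bound

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many colors a W-streaming algorithm with $\tilde O(n)$ space needs in order to edge-color a simple graph with $n$ vertices and maximum degree $\Delta$. Offline, $\Delta+1$ colors suffice. For random order streams, the best known one-pass algorithm [Charikar and Liu, 2021] uses $\Delta+\Delta/\mathrm{polylog}\,n$ colors.

We show that the answer for random order streams is $\Delta+\tilde\Theta(\sqrt\Delta)$. We give a one-pass algorithm that uses $\Delta+O(\sqrt{\Delta\log n})$ colors, and we prove that its additive term is optimal up to polylogarithmic factors.

We also show that extra passes cannot replace the random order. On adversarial order streams, computing even an $O(\Delta)$-coloring in $\tilde O(n)$ space requires $2^{\Omega(\sqrt{\log n})}$ passes.

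## 1 Introduction

A graph streaming algorithm reads the edges of a graph one at a time, with memory close to linear in the number of vertices. When the answer is as long as the input, it cannot be kept in memory either. The *W-streaming model* [DFR09] therefore lets the algorithm write its answer to an output stream. Edge coloring is a basic problem in this model. Edges that share an endpoint must get different colors, although the algorithm forgets almost all the colors it has reported.

Behnezhad et al. [BDH+19] introduced the problem for both adversarial and random edge orders. In adversarial order they obtained $O(\Delta^2)$ colors in $\tilde O(n)$ space, and asked whether $O(\Delta)$ colors are possible. (The notation $\tilde O,\tilde\Theta$ hides powers of $\log n$.) After the trade-offs of [CL21, ASZ22], the bound was reduced to $\tilde O(\Delta^{1.5})$ by Chechik, Mukhtar and Zhang [CMZ24] and by Saneian and Behnezhad [SB24]. Chechik, Chen and Zhang [CCZ25] then reached $\tilde O(\Delta^{4/3+\epsilon})$.

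In random order, [BDH+19] used $2e\Delta$ colors, and Charikar and Liu [CL21] improved this to $\Delta+\Delta/\mathrm{polylog}\,n$. The excess over Vizing's bound is still almost linear in $\Delta$. This leaves two questions. How close to Vizing's bound can one get in random order? And can a few additional passes achieve something comparable in adversarial order? We answer both.

### 1.1 Our results

Our main result is the following pair of matching bounds. Logarithms are in base 2, and $n$ is sufficiently large.

**Theorem 1.1.** *There is a one-pass randomized W-streaming algorithm with $\tilde O(n)$ space that, given any simple graph in uniformly random order, outputs a proper edge coloring with $\Delta+O(\sqrt{\Delta\log n})$ colors with high probability. It needs to know neither $\Delta$ nor the number of edges.*

**Theorem 1.2.** *Let $\log^{200}n\le\Delta\le n^{1/5}$ and $1\le b\le\Delta^{1/4}$. Suppose a one-pass algorithm with $nb$ bits of memory colors every simple bipartite graph of maximum degree at most $\Delta$, given in uniformly random order, with $\Delta+q$ colors with probability at least $2/3$. Then $q\ge\sqrt{\Delta/b}\,/\log^8 n$.*

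The tool behind Theorem 1.2 also handles many passes. The next bound holds even in the full model of [DFR09], where each pass may write an intermediate stream for the next pass to read.

**Theorem 1.3.** *Let $\Delta\le n^{1/3}$ be sufficiently large, and put $g_0=2^{\sqrt{\log\Delta}/100}$. Suppose a $p$-pass algorithm with $S$ bits of memory colors every simple bipartite graph of maximum degree at most $\Delta$, given in any order, with $g_0\Delta$ colors with probability at least $2/3$. Then $pS>g_0n$.*

For $\Delta=\lfloor n^{1/3}\rfloor$, an $\tilde O(\Delta)$-coloring in $\tilde O(n)$ space therefore takes $2^{\Omega(\sqrt{\log n})}$ passes. So the question of [BDH+19] has a negative answer even with polylogarithmically many passes. We do not prove a matching upper bound for Theorem 1.3.

### 1.2 Related work

With $\tilde O(n\sqrt\Delta)$ space, $O(\Delta)$ colors are achievable in adversarial order [SB24, GS24]. The best published space lower bound that we know of is $\Omega(n)$ bits, for $2\Delta-1$ colors and a constant number of passes [CMNS24]. In the online model, memory is unlimited but each edge must be colored on arrival. There, $(1+o(1))\Delta$ colors suffice when $\Delta=\omega(\log n)$, both in random order [BGW21] and in adversarial order [BSVW24].

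We borrow several ideas. Phases, random shifts and a separate treatment of leftover edges appear in [CMZ24]. The reduction to bipartite graphs is standard [CL21, SB24]. Lemma 2.4 adapts the argument of Goel, Kapralov and Khanna [GKK09], which maps violations of Hall's condition to cuts. The lower bounds start from the usual simulation of a streaming algorithm by a communication protocol.

### 1.3 Technical Overview

Charikar and Liu cut the stream into intervals that fit in memory and give each interval its own palette. If the typical degree in an interval is $s$, the largest degree is at least about $s+\sqrt s$. Hence a $1/\sqrt s$ fraction of the colors is wasted. To do better, a vertex that receives few edges now must be able to use its spare colors much later. It can fall $\sqrt\Delta$ colors behind, and it cannot store their names.

We offer some colors twice. Each vertex is invited to exactly one of the two offers, so no conflict can arise. A vertex that is ahead of schedule takes more early offers, and a vertex that is behind takes more late ones. On level $j$ the two offers are $4^j$ intervals apart, and the level absorbs the degree fluctuations on that time scale. This takes $O(1)$ words per vertex and level.

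For this to work, an offer must match almost all its invited vertices using only $\tilde O(n)$ edges. Our invitation probabilities are linear in the degree fluctuations, so they average to nearly $1/2$ over every neighborhood. The invited vertices thus induce a nearly regular graph among the edges yet to arrive. We show that a sample of logarithmic degree from such a graph has an almost perfect matching, with polynomially small error.

Both lower bounds rest on one lemma. If an algorithm with little memory never repeats a color at a vertex, then it essentially follows a *forecast*. The forecast says when each vertex may use each color, and its restriction to any part of the stream has a short description.

For Theorem 1.2, one side of a bipartite graph is slightly larger than the other, so every color is missed by some vertices on the larger side. Until shortly before the end, the algorithm cannot tell which of these vertices have full degree. They must then use many colors that are free at very few neighbors, and no short forecast can predict when the chance to do so will come.

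For Theorem 1.3, vertices fall silent at random on $\Theta(\sqrt{\log\Delta})$ nested time scales. We show that a short forecast loses a constant factor on each scale.

## 2 Edge coloring with nearly optimal palette size

We first treat bipartite graphs. By König's theorem, a stored bipartite graph of maximum degree $d$ can be colored with $d$ colors. Section 2.3 handles general graphs.

### 2.1 Algorithm description

**Preparation.** Let $\kappa$ be a large integer constant, and put
$$L=\lceil\log n\rceil,\qquad K=\kappa^2L^2,\qquad s=8\kappa KL .$$
Note that $\sqrt{sL}=K\sqrt{8/\kappa}$.

The algorithm attaches increasing *times* to the edges, with independent exponential gaps of mean 1. When the stream ends, one more gap gives the end time $\tau^*$, which is at most $n^3$ with high probability. Since the order is random, the times of the edges are independent and uniform in $(0,\tau^*)$ conditioned on $\tau^*$. The analysis conditions on $\tau^*$ and writes $r=\Delta/\tau^*$. Keeping real numbers to $O(\log n)$ bits changes the run with negligible probability.

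The *phases* are the time ranges $(0,1]$ and $(\tau_0,2\tau_0]$ for $\tau_0=1,2,4,\dots$. Different phases use different colors. Let $d^0_v$ be the degree of $v$ at time $\tau_0$. A phase is *small* if it is the first one or if $\max_v d^0_v<s$. A small phase is stored and colored offline.

Fix a phase that is not small, and let $T=\lceil\max_v d_v^0/s\rceil$. Cut the phase into $T$ equal *intervals*, and each interval into $8K$ equal *slots*. An interval is processed once it has been read completely. In each slot, every vertex $v$ receives an independent Poisson number of dummy *loops*, with mean
$$\pi_v=\frac{s-d^0_v/T}{8K}\ge 0 .$$
A loop adds one to the degree of $v$ and may cover $v$ in a matching, but it is never reported. Let $D_v(t)$ be the degree of $v$ in interval $t$, including loops, and put
$$Z_v(t)=\sum_{i=1}^{t}(D_v(i)-s),\qquad Z_v(t)=0\text{ for }t\le0 .$$

**Offers.** An *offer* consists of a slot and a set $S$ of *invited* vertices, chosen before the interval begins. Consider the edges and loops of the slot that lie inside $S$. The offer draws a random matching from them, so as to maximize the smallest probability that a vertex of $S$ is covered. Flow computations and dependent rounding [GKPS06] do this in near-linear space. An invited vertex that is not covered has a *miss*.

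**Shared colors.** Let $J$ be the least integer with $4^J\ge T$. For $0\le j\le J$, let $Z^j_v$ be the piecewise linear function with breakpoints
$$Z^j_v(p4^j)=Z_v((p-1)4^j),\qquad p=0,1,2,\dots$$
For each *level* $0\le j<J$, put
$$W^j_v=Z_v^j-Z_v^{j+1},\qquad M_j=2^jK,\qquad y^j_v(p)=W^j_v(p4^j)/M_j .$$
The definitions give two properties.

- **(P1)** $\sum_{j<J}W_v^j(t)=Z_v(t-1)$ for integers $0\le t\le T$. Indeed, the sum telescopes and $Z^J_v$ vanishes on $[0,T]$.
- **(P2)** $W^j_v$ is linear between consecutive multiples of $4^j$. The value $W^j_v(p4^j)$ is a convex combination of two differences $Z_v((p-1)4^j)-Z_v(t')$ with $0\le(p-1)4^j-t'\le8\cdot4^j$. The coefficients and the values $t'$ do not depend on $v$. In particular, $y^j_v(p)$ is known after interval $(p-1)4^j$, and $y_v^j(0)=0$.

Level $j$ has its own colors, indexed by integers $i>-M_j$. Let $n_j(t)=\lfloor Kt/2^j\rfloor$. For each $i$ with $n_j(t-1)<i\le n_j(t)$, interval $t$ contains the *early* offer of color $i$ and the *late* offer of color $i-M_j$.

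To decide which offer it attends, vertex $v$ draws one uniform shift $\theta_v^j\in[0,1)$ per level and sets
$$x^j_v(i)=\tfrac12+y^j_v(\lceil i/M_j\rceil),\qquad e^j_v(i)=\Big\lfloor\theta^j_v+\sum_{i'\le i}x^j_v(i')\Big\rfloor-\Big\lfloor\theta^j_v+\sum_{i'<i}x^j_v(i')\Big\rfloor .$$
It is invited to the early offer of color $i$ if $e^j_v(i)=1$, and to the late offer otherwise. By (P2), these values are available in time.

**Processing intervals.** Let $N(t)=\sum_{j<J}n_j(t)$. Let $\Phi_v(t)$ count the invitations of $v$ to shared colors in the first $t$ intervals, and put
$$a_v(t+1)=K+\Phi_v(t)-N(t)-Z_v(t).\tag{1}$$
The algorithm aborts if some $x^j_v(i)\notin[0,1]$ or some $a_v(t)\notin[0,2K]$. Interval $t$ is processed as follows.

1. Run the offers of shared colors in distinct slots, and report each matching in the offered color. There are at most $2(2K+J)\le6K$ such offers.
2. Run $2K$ *filler* offers in other slots. Each vertex $v$ is invited to a uniformly random set of $a_v(t)$ of them.
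3. Take the filler matchings together with the edges *carried* from interval $t-1$. Color this graph optimally with fresh colors.
4. Consider the edges and loops of interval $t$ that belong to no matching. A vertex with $f$ misses in this interval marks a uniformly random set of $f$ of those incident on it. Marked edges become *leftover*. Unmarked edges are carried to interval $t+1$.

The invitations do not depend on the matchings or on the marks.

**Coloring leftover edges.** Leftover edges are kept in a buffer. Whenever its maximum degree is at least $\kappa sL$ after an interval, the buffer is colored with fresh colors and emptied. When the phase or the stream ends, all edges still in memory are colored with fresh colors.

| Notation | Meaning |
|---|---|
| $s$ | target degree in an interval, including loops |
| $Z_v(t)$ | how far $v$ is ahead of the target after $t$ intervals |
| $W_v^j$ | the part of this deviation absorbed by level $j$ |
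| $N(t)$ | number of early offers in the first $t$ intervals |
| $\Phi_v(t)$ | invitations of $v$ to shared colors in the first $t$ intervals |
| $a_v(t)$ | filler invitations of $v$ in interval $t$ |

### 2.2 Proof of correctness

Let $U_v(\tau)$ be the set of neighbors $u$ of $v$ for which the edge $uv$ arrives after time $\tau$.

**Lemma 2.1.** *With high probability, every small phase has maximum degree $O(s)$, and every other phase satisfies the following.*

*(a) $r\tau_0\le2sT$ and $sT\le r\tau_0+O(\sqrt{r\tau_0L}+s)$.*

*(b) Let $0\le t<t'$, where interval $t'$ ends before $\tau^*$. Let $U$ be a single vertex, or a set $U_v(\tau)$ where $\tau$ is a slot boundary no earlier than the end of interval $t'$. Then*
$$\Big|\sum_{u\in U}\big(Z_u(t')-Z_u(t)\big)\Big|\le\frac K{10}\sqrt{|U|(t'-t)} .$$

*Proof.* We use the Chernoff bound in this form: a binomial or Poisson variable of mean $\mu$ equals $\mu\pm O(\sqrt{\mu L}+L)$, except with probability $n^{-20}$. The first phase has $O(L)$ edges. Applying the bound to degrees gives (a) and the claim on the other small phases.

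For (b) with $U=U_v(\tau)$, condition on the times of the edges at $v$. This fixes $U$. Let $F$ be the set of edges incident on $U$ but not on $v$; their times are still independent and uniform. If $U$ is a single vertex, let $F$ be all its edges. Each edge of $F$ has exactly one endpoint in $U$, and $|F|\le|U|\Delta$.

Put $w=t'-t$. The sum in (b) equals
$$\Big(X-\frac wTX^0\Big)+\Big(Y-8Kw\sum_{u\in U}\pi_u\Big).$$
Here $X$ counts the edges of $F$ in intervals $t+1,\dots,t'$, $X^0$ counts those before time $\tau_0$, and $Y$ counts the loops at $U$ in these intervals. For each fixed value of $T$, the means of $X$ and $(w/T)X^0$ are equal. We take a union bound over the at most $n$ possible values. The variable $Y$ is Poisson, with the mean that is subtracted from it.

By (a) and $w\le T$, the total deviation is $O(\sqrt{|U|swL})$, with a constant independent of $\kappa$. Since $\sqrt{sL}=K\sqrt{8/\kappa}$, the claim follows for large $\kappa$. ∎

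**Lemma 2.2.** *Fix times and loops that satisfy Lemma 2.1. Then the algorithm does not abort. For an offer whose slot starts at time $\tau$, the vertices are invited independently, with probabilities $q_u$ such that*
$$\Big|\sum_{u\in U}\big(q_u-\tfrac12\big)\Big|\le\sqrt{|U|}\qquad\text{for every }U=U_v(\tau).$$

*Proof.* Let $U$ be a single vertex or a set $U_v(\tau)$. By (P2) and Lemma 2.1(b), the values $y$ known at time $\tau$ satisfy
$$\Big|\sum_{u\in U}y^j_u(p)\Big|\le\frac{K\sqrt{8\cdot4^j|U|}}{10\cdot2^jK}\le\frac{\sqrt{|U|}}2.\tag{2}$$
So $x^j_u(i)\in[0,1]$, and $e_u^j(i)$ is a bit with mean $x^j_u(i)$. This proves the bound for offers of shared colors.

Next fix $u$, $j$ and $t\ge1$, and abbreviate $\nu=n_j(t)$, $M=M_j$ and $e=e^j_u$. The number of level-$j$ invitations of $u$ in the first $t$ intervals is
$$\sum_{i=1}^{\nu}e(i)+\sum_{i=1-M}^{\nu-M}(1-e(i))=\nu+\sum_{i=\nu-M+1}^{\nu}e(i)-\sum_{i=1-M}^{0}e(i).$$
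Each sum on the right telescopes, so it is within 1 of its mean. Put $p=\lceil t/4^j\rceil$ and $\beta=Kt/2^j-\nu\in[0,1)$. By the linearity in (P2), the mean of the whole expression is
$$\nu+W^j_u(t)+\beta\big(y^j_u(p-1)-y^j_u(p)\big).$$
Summing over the levels and using (P1) and (1), we get
$$a_u(t+1)=K-\big(Z_u(t)-Z_u(t-1)\big)+\varepsilon_u .$$
By (2), the errors satisfy $|\varepsilon_u|\le3J$ and $|\sum_{u\in U}\mathbb E\,\varepsilon_u|\le J\sqrt{|U|}$.

Lemma 2.1(b) now gives $|a_u(t+1)-K|\le K/10+3J\le K$. Also $a_u(1)=K$, so there is no abort. A filler offer has $q_u=\mathbb E\,a_u/(2K)$, and hence
$$\Big|\sum_{u\in U}\big(q_u-\tfrac12\big)\Big|\le\frac{K/10+J}{2K}\sqrt{|U|}.$$
Independence holds because each vertex uses its own random choices. ∎

**Lemma 2.3.** *Under the same assumption, the coloring is proper. For $t\ge1$, Step 3 of interval $t+1$ uses at most $s-N(t)+N(t-1)$ colors.*

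*Proof.* A shared color is used on at most two matchings, whose vertex sets are disjoint. Every other color is used in a single offline coloring. So the coloring is proper.

In interval $t$, every invitation of $v$ removes one edge or loop at $v$, either through a matching or through a mark. There are enough of them to mark, since $D_v(t)\ge s-K\ge8K$. So $v$ carries at most $D_v(t)-(\Phi_v(t)-\Phi_v(t-1))-a_v(t)$ edges. The filler matchings of the next interval add at most $a_v(t+1)$. By (1), these two bounds sum to exactly $s-N(t)+N(t-1)$. ∎

It remains to show that misses are rare. We use Karger's cut-counting theorem [Kar99]: a weighted graph with $k$ vertices and minimum cut $c>0$ has at most $k^{2\alpha}$ cuts of weight at most $\alpha c$, for every integer $\alpha\ge1$.

**Lemma 2.4.** *Let $\Gamma$ be a simple bipartite graph on at most $n$ vertices. Let $\mu\ge100L$, $p\in(0,1]$ and $p\le\gamma\le\mu/4$. Suppose that numbers $\sigma_v\ge0$ satisfy*
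$$\mu-\gamma\le p\deg_\Gamma(v)+\sigma_v\le\mu\qquad\text{for all }v.$$
*Independently, keep each edge with probability $p$ and give each $v$ a loop with probability at least $1-e^{-\sigma_v}$. With probability at least $1-n^{-10}$, the sample has a distribution over matchings that covers each vertex with probability at least $1-3\gamma/\mu$.*

*Proof.* Put $\eta=3\gamma/\mu$. Give each edge of $\Gamma$ weight $p$, and join a new vertex $o$ to each $v$ with weight $\sigma_v+\gamma$. Any one vertex $v$ can send $\sigma_v+\gamma$ units of flow directly to $o$, and $p$ more units through each neighbor. This uses $p\le\gamma$ and the simplicity of $\Gamma$. So the minimum cut has weight at least $\mu$.

Suppose that a set $A$ on one side receives no loop, and that its neighborhood $A'$ in the sample has $|A'|<(1-\eta)|A|$. Let $x$ be $\sigma(A)$ plus the weight of the edges of $\Gamma$ from $A$ to vertices outside $A'$. Define $x'$ in the same way, with $A$ and $A'$ exchanged. Then
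$$x-x'\ge(\mu-\gamma)|A|-\mu|A'|\ge2\gamma|A|\ge\gamma|A\cup A'| .$$
The cut around $A\cup A'$ therefore has weight $x+x'+\gamma|A\cup A'|\le2x$.

None of the edges and loops counted by $x$ was sampled. For a fixed pair $(A,A')$, this has probability at most $e^{-x}$. Each cut comes from at most two pairs, so a violating pair exists with probability at most
$$\sum_{\alpha\ge1}2(n+1)^{2\alpha+2}e^{-\alpha\mu/2}\le n^{-10}.$$

Suppose there is no violating pair. The fractional form of Hall's theorem gives a fractional matching with load at least $1-\eta$ at every loopless left vertex. It is a convex combination of matchings, so a random matching covers each such vertex with probability at least $1-\eta$. The same holds on the right.

Draw one matching for each side. By the Mendelsohn–Dulmage theorem, a single matching covers both the left vertices covered by the first and the right vertices covered by the second. Finally, add a loop at each uncovered vertex that has one. ∎

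Let $\rho_t$ be the time from the end of interval $t$ to $\tau^*$, measured in interval lengths.

**Lemma 2.5.** *With high probability over the times, loops and invitations, the following holds. Every offer in every interval $t$ misses each invited vertex with probability at most*
$$\eta_t=\min\big\{1,\;O(\min\{T,\rho_t\}^{-1/2})\big\}.$$

*Proof.* Assume $\rho_t\ge1$. Consider an offer with invited set $S$. Let its slot start at time $\tau$, which is $\rho\ge\rho_t$ interval lengths before $\tau^*$. Conditioned on the history up to $\tau$, the remaining edges fall in the slot independently, each with probability $p=1/(8K\rho)$.

Put $\lambda_v=\deg_G(v)\tau_0/(T\tau^*)$, which is at most $2s$. With high probability,
$$d^0_v/T=\lambda_v\pm O(\sqrt{sL/T}),\qquad|U_v(\tau)|=\lambda_v\rho\pm O(\sqrt{s\rho L}).$$
By Lemma 2.2 and the Chernoff bound, also $|U_v(\tau)\cap S|=\lambda_v\rho/2\pm O(\sqrt{s\rho L})$ with high probability. The terms in $\lambda_v$ now cancel:
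$$p\,|U_v(\tau)\cap S|+\frac{\pi_v}2=\frac{\kappa L}2\pm O(\min\{T,\rho\}^{-1/2}).$$

Whether this estimate holds for all $v$ is determined by the history up to $\tau$. When it does, apply Lemma 2.4 to the graph of remaining edges inside $S$, with $\sigma_v=\pi_v/2$, $\gamma=\Theta(\min\{T,\rho\}^{-1/2})$ and $\mu=(\kappa L+\gamma)/2$. A union bound over the offers finishes the proof. ∎

**Lemma 2.6.** *With high probability, the leftover edges of a phase use $O(K\sqrt T+sL)$ colors.*

*Proof.* Fix times, loops and invitations that satisfy Lemmas 2.1 and 2.5. The remaining random choices are independent between intervals.

In interval $t$, a vertex has at most $8K\eta_t$ misses in expectation. It chooses its marks among at least $s-9K\ge s/2$ edges and loops. A vertex $u$ has at most $2s$ edges in the interval. So it gains at most $2s$ leftover edges, and in expectation it gains at most
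$$8K\eta_t\Big(1+\frac{2s}{s/2}\Big)=40K\eta_t .$$

By the Chernoff bound, the leftover edges of every range $I$ of intervals have maximum degree at most $C(K\sum_{t\in I}\eta_t+sL)$ with high probability, for an absolute constant $C$. Take $\kappa\ge2C$. If the buffer collected during $I$ reaches degree $\kappa sL$, then its degree is at most $2CK\sum_{t\in I}\eta_t$. These ranges are disjoint, and $\sum_t\eta_t=O(\sqrt T)$. The last buffer costs $O(sL)$ colors. ∎

**Corollary 2.1.** *On a bipartite graph, with high probability, the algorithm uses $\Delta+O(\sqrt{\Delta L}+L^5)$ colors and $O(nL^4)$ words.*

*Proof.* Consider a phase that is not small. Suppose it lasts for time $\lambda\le\tau_0$ and completes $t^*\le T\lambda/\tau_0$ intervals. It uses at most $N(t^*)+\sum_jM_j=N(t^*)+O(K\sqrt T)$ shared colors. By Lemma 2.3, Step 3 uses at most $st^*-N(t^*)+O(K)$ colors in total. The edges in memory at the end of the phase need $O(sL)$ colors.

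By Lemmas 2.6 and 2.1(a), the phase therefore uses at most
$$st^*+O(K\sqrt T+sL)\le r\lambda+O(\sqrt{r\tau_0L}+L^4)$$
colors. A small phase uses $O(s)$ colors. There are $O(L)$ phases, the terms $r\lambda$ sum to at most $\Delta$, and the square roots form a geometric series.

The algorithm stores two intervals and the buffer, which is $O(nsL)$ edges. For each vertex and level it needs $O(1)$ words: the shift, the last few breakpoints, and the two partial sums of $x^j_v$ used for the early and late offers. ∎

### 2.3 Adaptation to general graphs

*Proof of Theorem 1.1.* Store the first $nL^{11}$ edges. If the stream ends there, use Vizing's theorem. Otherwise $\Delta\ge L^{11}$, and we feed the stored edges, followed by the rest of the stream, to the following algorithm.

Give every vertex a random string of $10L$ bits. With high probability the strings are distinct. Let $G_i$ consist of the edges whose endpoints' strings first differ in position $i$. Each $G_i$ is bipartite and arrives in random order. With high probability its maximum degree is at most $2^{-i}\Delta+O(\sqrt{2^{-i}\Delta L}+L)$.

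Apply Corollary 2.1 to all the graphs $G_i$, with disjoint palettes. The space is $\tilde O(n)$. The number of colors is $\Delta+O(\sqrt{\Delta L}+L^6)=\Delta+O(\sqrt{\Delta L})$. ∎

## 3 Lower bounds on the palette size

### 3.1 Forecasting the use of colors

Let the stream be divided into consecutive *segments* $E_1,\dots,E_T$. If a pass writes an intermediate stream, the part written while reading segment $\ell$ is segment $\ell$ of the next pass. Anything written at the end of a pass belongs to the last segment.

The *record* at a boundary between segments lists the memory states at that boundary in all passes. We assume that it has at most $B$ bits, so any $B\ge pS$ will do. We fix the algorithm's coins by averaging, using separate coins for each pass and segment. Its behavior on a range of segments is then determined by their contents and by the record at the left end of the range.

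We also run the algorithm on inputs that violate its promise, keeping it within its memory bound. A run is *correct* if the input is simple with maximum degree at most $\Delta$, and the output is a proper coloring from the palette $[Q]$. (If the algorithm chooses its own $O(\log n)$-bit color names, we guess its palette. This multiplies the success probability by $n^{-O(Q)}$, which both proofs absorb.)

An edge is *prompt* if its color is reported during its own segment, in any pass.

**Lemma 3.1.** *Suppose the segments are independent, and $\mathbb E\,2^{|E_\ell\cap P|}\le2^B$ for every set $P$ of at most $n\Delta$ vertex pairs. Then the probability that the run is correct and more than $3B$ edges of $E_\ell$ are not prompt is at most $2^{-B}$.*

*Proof.* Fix the other segments. The set $P$ of edges reported outside segment $\ell$ is determined by the record at its right end, so it takes at most $2^B$ values. In a correct run, $|P|\le n\Delta$. For each such value, Markov's inequality gives $\Pr[|E_\ell\cap P|>3B]\le2^{-2B}$. ∎

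Now let $T=2^H$ with $H\ge1$, and view the segments as the leaves of a complete binary tree. Each node has an independent random *seed*, and each segment is a function of the seeds on its root-to-leaf path.

Let $\Omega$ be a finite set. For each $\ell$, let $U_\ell\subseteq\Omega$ be determined by $E_\ell$ and the record at its left end. A *forecast* $\Pi$ assigns a subset of $\Omega$ to each node. The root gets $\Omega$, and the sets of two siblings partition the set of their parent.

**Lemma 3.2.** *Let $\gamma,\epsilon\in(0,1)$ and $B\ge\log(2H/\epsilon)$. Suppose that, with probability at least $2^{-B}$, the sets $U_\ell$ are pairwise disjoint and have total size at least $\gamma|\Omega|$. Then, for some $B'=O(BH^5/\epsilon^4)$, there are families $\mathcal P_z$ of subsets of $\Omega$, one for each node $z$, with these properties.*

*(a) $|\mathcal P_z|\le2^{B'}$, and $\mathcal P_z$ depends only on the seeds of the proper ancestors of $z$.*

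*(b) With probability at least $\epsilon2^{-B-3}$, some forecast has $\Pi(z)\in\mathcal P_z$ for all $z$ and*
$$\sum_\ell|U_\ell\cap\Pi(\ell)|\ge(\gamma-\epsilon)|\Omega| .$$

*Proof.* We first replace disjointness by a test with a short outcome. Put $\eta=\epsilon^2/(32H^2)$, and sample $k=\lceil(B+\log(4/\eta))/\eta^2\rceil$ independent uniform elements of $\Omega$.

A run is *accepted* if no sampled element lies in two sets $U_\ell$, and at least $(\gamma-\eta)k$ of the samples lie in one. A run is *bad* if more than $\eta|\Omega|$ elements lie in at least two sets, or if $|\bigcup_\ell U_\ell|<(\gamma-2\eta)|\Omega|$.

A run as in the hypothesis is accepted with probability at least $1/2$. A bad run is accepted with probability at most $e^{-2\eta^2k}\le\eta2^{-B-2}$. So we can fix a sample for which
$$\Pr[\text{accepted}]-\eta^{-1}\Pr[\text{accepted and bad}]\ge2^{-B-2}.$$
From now on, condition on acceptance. The run is then bad with probability at most $\eta$. A uniform element $f\in\Omega$ lies in some $U_\ell$ with probability at least $\gamma-3\eta$, and in at least two of them with probability at most $2\eta$.

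Let $W\in\{0,\dots,T\}^k$ list, for each sampled element, the index of the set that contains it, or 0 if there is none. For an internal node $z$, let $R_z$ consist of:

- the list $W$;
- the seeds of $z$ and its ancestors;
- the records at the two ends and at the midpoint of $z$ and of each ancestor.

We claim that the two halves of $z$ are independent given $R_z$. Once the seeds in $R_z$ are fixed, the other seeds form three independent groups: those in the left subtree, those in the right subtree, and the rest. Prescribing the records imposes one condition on each range between consecutive prescribed boundaries, namely that the algorithm turns the left record into the right one. These conditions are also sufficient, by induction over the passes. Prescribing $W$ imposes one condition on each $U_\ell$, and it implies acceptance. Every condition involves only one of the three groups, which proves the claim.

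Let $p_0(f)$ and $p_1(f)$ be the probabilities, given $R_z$, that $f$ lies in some $U_\ell$ in the left and in the right half of $z$. Build $\Pi$ from the root down, sending each $f\in\Pi(z)$ to the child with the larger probability, and to the left in a tie. The sets of both children are functions of $R_z$. Apart from seeds, $R_z$ has at most $k\log(T+1)+(H+2)B$ bits. Taking each family to be the set of possible values proves (a).

Now follow a uniform element $f$ down the tree. The event $f\in\Pi(z)$ is determined by $R_z$. Consider one step, and the event that $f$ lies in some $U_\ell$ below the current node but in none below the chosen child. Its probability is at most
$$\mathbb E\min(p_0,p_1)\le\sqrt{\mathbb E\,p_0p_1}\le\sqrt{2\eta}.$$
The last inequality holds because $p_0p_1$ is the conditional probability that $f$ occurs in both halves.

Hence $f$ reaches a leaf $\ell$ with $f\in U_\ell$ with probability at least $\gamma-3\eta-H\sqrt{2\eta}\ge\gamma-\epsilon/2$. The fraction of such elements is therefore at least $\gamma-\epsilon$ with conditional probability at least $\epsilon/2$. Multiplying by the probability of acceptance gives (b). ∎

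### 3.2 Random order streams

We prove Theorem 1.2. Let $N$ be the largest multiple of $\Delta$ that is at most $n/2$, and put
$$B=nb,\qquad a=\Big\lfloor\frac{\sqrt{\Delta/b}}{L^5}\Big\rfloor,\qquad r=a^2L .$$
The assumptions give
$$bL^{10}\le a,\qquad rb\le\Delta/L^9.\tag{3}$$
It suffices to derive a contradiction from $q\le a/L^2$.

**The input.** There are $N$ left vertices. Each is independently *full*, with $\Delta$ stubs, or *short*, with $\Delta-8a$ stubs, with equal probability. There are $N-aN/\Delta$ right vertices, with $\Delta$ stubs each. Every left stub draws an independent uniform time in $(0,1)$. In order of time, each left stub is joined to a uniformly random unused right stub, if one remains.

The *prefix* is the time range up to $1-r/\Delta$, and the *tail* is the rest. We will divide the tail into $k$ equal segments. Call $k$ *admissible* if it is a power of two and $d=r/k\ge L^2$.

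With high probability at least a quarter of the left vertices are short, and then at least $aN$ right stubs always remain unused. Given such types, the graph is independent of the times. It is simple with probability at least $(1-\Delta^2/(aN))^{N\Delta}\ge e^{-2\Delta^3/a}$. Given the graph, the times are *typical* with high probability, in the following sense.

- Every left vertex has prefix degree $\Delta-r\pm O(\sqrt{rL})$.
- For every admissible $k$, every tail segment has maximum degree at most $2d$ and at least $dN/2$ edges.

So we can fix the coins such that, with probability at least $e^{-\Delta^3}$, every left stub is joined, the times are typical and the run is correct.

For an admissible $k$, the *layout* consists of the types, the times, and the sets of right stubs used by the prefix and by each tail segment. Given the layout, these $k+1$ segments are independent uniform bijections between stubs.

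In a bijection of size $m$, any $i$ given stub pairs all occur with probability at most $(m-i)!/m!\le(e/m)^i$. So for a typical layout and any set $P$ of vertex pairs,
$$\mathbb E\,2^{|E_\ell\cap P|}\le\sum_{i\ge0}\frac{(4d^2|P|)^i}{i!}\Big(\frac{2e}{dN}\Big)^i\le\exp(22\,d|P|/N).\tag{4}$$
For the prefix, the same bound holds with $\Delta$ in place of $d$. Thus Lemma 3.1 applies, and we may also require that every segment, for every admissible $k$, has at most $3B$ edges that are not prompt. Let $\mathcal E$ be the event that all these requirements hold. Then $\Pr[\mathcal E]\ge e^{-\Delta^3}/2$.

**Many colors are rarely free.** A color is *free* at a vertex if it was not reported there during the prefix. Each color class is a matching. So, on $\mathcal E$, each color is free at $aN/\Delta$ or more left vertices, and at fewer right vertices than left vertices.

Group the colors by their number of free left vertices, in dyadic ranges. There are at most $L$ groups. By averaging, there is a fixed $\rho\ge a/\Delta$ with the following property. On a part $\mathcal E'$ of $\mathcal E$ of probability at least $\Pr[\mathcal E]/L$, at least $\Delta/L$ colors are free at between $\rho N/2$ and $\rho N$ left vertices.

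Let $F$ be the set of pairs $(u,c)$ where $c$ is one of these colors and is free at the left vertex $u$. The prefix determines $F$. On $\mathcal E'$,
$$|F|\ge\frac{\rho N\Delta}{2L}\ge\frac{aN}{2L}.\tag{5}$$
At least $N(\Delta-2r)-3B$ edges are reported in the prefix, so $|F|=O(rN)$. By (3) and (5), this gives $\rho=O(L^{-8})$.

Let $k$ be the least power of two that is at least $\max\{2,r\rho L\}$. It is admissible, and $d\rho\le1/L$. By (3) and (5),
$$kBL^5=O\big((1+r\rho L)\,bNL^5\big)=o(|F|).\tag{6}$$

**The tail must use these colors.** Given the prefix, the types of the left vertices are independent. For a vertex with typical prefix degree $x$, the likelihood ratio of short to full is
$$\frac{\binom{\Delta-8a}{x}}{\binom{\Delta}{x}}\Big(\frac\Delta r\Big)^{8a}\le\Big(\frac{\Delta-x}r\Big)^{8a}\le\big(1+O(1/a)\big)^{8a}=O(1).$$
So each left vertex is full with conditional probability at least some constant $c_0>0$.

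A vertex lies in at most $2\Delta$ pairs of $F$. By the Chernoff bound, at least $c_0|F|/2$ pairs of $F$ belong to full vertices, except with probability $e^{-\Omega(|F|/\Delta)}\le e^{-N/\Delta}$. This is much smaller than $\Pr[\mathcal E']$, since $n\ge\Delta^5$.

For a tail segment $\ell$, let $U_\ell$ contain the pairs $(u,c)\in F$ for which some edge $uv\in E_\ell$ satisfies two conditions: $c$ is the first color reported for $uv$ during that segment, and $c$ is free at $v$.

In a correct run the sets $U_\ell$ are disjoint, and each full vertex leaves only $q$ colors unused. Hence, with probability at least $\Pr[\mathcal E']/2\ge2^{-B}$, the event $\mathcal E'$ holds and
$$\sum_\ell|U_\ell|\ge c_0|F|/2-qN-3B(k+1)\ge c_0|F|/3 .$$

Fix a layout and a prefix under which this still has probability at least $2^{-B}$. Apply Lemma 3.2 to the $k$ tail segments, with $\Omega=F$, $\gamma=c_0/3$ and $\epsilon=c_0/6$, using seeds only at the leaves. We get fixed families with $B\le B'=O(BL^5)$. With probability $\Omega(2^{-B})$, some forecast from these families satisfies
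$$\sum_\ell|U_\ell\cap\Pi(\ell)|\ge c_0|F|/6.\tag{7}$$

**No forecast is this good.** Fix a segment $\ell$ and a set $A\in\mathcal P_\ell$. Let $P$ consist of the vertex pairs $uv$ for which some $(u,c)\in A$ has $c$ free at $v$. Then $|P|\le\rho N|A|$ and $|U_\ell\cap A|\le|E_\ell\cap P|$. By (4), the bound $d\rho\le1/L$ and Markov's inequality,
$$|U_\ell\cap A|\le32|A|/L+3B'$$
except with probability $2^{-3B'}$. So this holds for all $\ell$ and $A$ at once, except with probability $k2^{-2B'}=o(2^{-B})$.

The leaf sets of a forecast partition $F$. The left side of (7) is therefore at most $32|F|/L+3kB'$, which is $o(|F|)$ by (6). This contradiction proves Theorem 1.2. ∎

### 3.3 Adversarial order streams with many passes

We prove Theorem 1.3. Asymptotics in this section are for $\Delta\to\infty$. Put
$$N=\lfloor n/2\rfloor,\qquad h=\big\lfloor\tfrac14\sqrt{\log\Delta}\big\rfloor,\qquad g=\lfloor2^{h/20}\rfloor,\qquad d=2^hg^7 .$$
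Since $g\ge3g_0$, it suffices to rule out an algorithm with $Q=g\Delta$ colors and records of $B=gN$ bits. Let $T=2^H$ be the power of two with $\Delta/4<g^7T\le\Delta/2$. Then $H\ge10h^2$.

**The input.** Each side has $N$ vertices. For $0\le i\le h$, *layer* $i$ of the binary tree consists of the nodes at depth $\lfloor iH/h\rfloor$. A node in layer $i<h$ has at least $2^{10h}$ descendants in the next layer.

The seed of a node $z$ in layers $1,\dots,h$ contains a fair bit $X_{u,z}$ for every left vertex $u$. The vertex $u$ is *active* at $z$ if all its bits on the path from the root to $z$ equal 1. In the segment of a leaf $\ell$, each pair of an active left vertex and a right vertex is an edge independently with probability $d/N$. These coins are part of the seed of $\ell$.

Every vertex has expected degree $g^7T\le\Delta/2$, and the expected number of edges is $m=g^7TN>N\Delta/4$. Put $B'=g^6N$, and call a probability *negligible* if it is $O(2^{-B'})$.

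Apply the Chernoff bound layer by layer to the number of active pairs $(u,z)$, with relative error $1/(1000h)$. Each step fails with probability $\exp(-\Omega(2^{10h}N/h^2))$. Then apply it to the edges. Except with negligible probability,
$$\text{there are }(1\pm0.01)m\text{ edges, and each segment has at most }2dN\text{ edges.}\tag{8}$$

A vertex has degree at most $\Delta$ with probability at least $1/2$. A vertex pair occurs at most once with probability at least $1-(Td/N)^2$, and $(Td)^2=o(N)$. All these events are decreasing in the underlying independent bits. By Harris's inequality, they hold together with probability at least $2^{-2N-o(N)}$. So we can fix the coins such that the run is correct with probability at least $2^{-3N}$.

**Applying the forecast lemma.** Let $\Omega$ be the set of all $2NQ$ vertex–color pairs. If the prompt edges of segment $\ell$ are each reported there once and are properly colored, let $U_\ell$ be the set of their endpoint–color pairs. Otherwise let $U_\ell=\emptyset$.

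Given the activity bits, the segments are independent, and
$$\mathbb E\,2^{|E_\ell\cap P|}\le\exp(d|P|/N).\tag{9}$$
So Lemma 3.1 applies, and it allows only $3BT=o(m)$ edges that are not prompt. With probability at least $2^{-B}$, the sets $U_\ell$ are therefore disjoint and have total size at least $1.96m$.

Apply Lemma 3.2 with $\epsilon=0.01m/|\Omega|\ge1/(800g)$. The families have size at most $2^{B'}$, because $BH^5g^4=o(B')$. With probability at least $2^{-2B}$, some forecast from them has $\sum_\ell|U_\ell\cap\Pi(\ell)|\ge1.95m$.

Call an edge of $E_\ell$ *predicted* if it contributes to $U_\ell$ and both of its pairs lie in $\Pi(\ell)$. When (8) holds, the forecast above predicts at least $0.9m$ edges. We now show that, except with negligible probability, every forecast from the families predicts only $o(m)$ edges. This is a contradiction, since $2^{-B'}=o(2^{-2B})$.

**Unpopular colors.** Put $w=dg^2=2^hg^9$. A color $c$ is *popular* at a leaf $\ell$ if $(u,c)\in\Pi(\ell)$ for at least $N/w$ left vertices $u$. Each color is popular at no more than $w$ leaves.

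At most $|\Pi(\ell)|N/w$ left–right vertex pairs share an unpopular color in $\Pi(\ell)$. Use (9) and a union bound over $\mathcal P_\ell$ and $\ell$. Except with negligible probability, each segment contains at most $2|\Pi(\ell)|/g^2+3B'$ of these pairs. So the number of predicted edges with unpopular colors is at most $4NQ/g^2+3B'T=o(m)$.

**Popular colors.** The average number of popular colors at a leaf is at most $Qw/T\le4^h$. So at most $T/4^h$ leaves have more than $16^h$ popular colors. By (8), these leaves hold $o(m)$ edges. Let $C_\ell$ be empty for these leaves, and let it be the set of popular colors for all other leaves.

For a node $z$ in layer $i$, let $t_{z,c}$ count the leaves $\ell$ below $z$ with $c\in C_\ell$. Define
$$\varphi_{z,c}=\sqrt{t_{z,c}/3^{h-i}},\qquad\Psi_i=\sum_{z\text{ in layer }i}\ \sum_{(u,c)\in\Pi^+(z)}\varphi_{z,c},$$
where $\Pi^+(z)$ consists of the pairs of $\Pi(z)$ whose vertex is a left vertex active at $z$. Each predicted edge of $E_\ell$ with a color in $C_\ell$ contributes a separate term 1 to $\Psi_h$. It thus remains to prove $\Psi_h=o(m)$. At the root,
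$$\Psi_0\le NQ\sqrt{w/3^h}\le4m\,g^{5.5}(2/3)^{h/2}=o(m).$$

Fix a node $z$ in layer $i<h$. Suppose it has $T_z$ leaves below it and $k\ge2^{10h}$ descendants $y$ in the next layer. Each pair of $\Pi(z)$ is passed to only one of them. So their total contribution to $\Psi_{i+1}$ is at most
$$Y_z=\sum_{(u,c)\in\Pi^+(z)}\max_yX_{u,y}\,\varphi_{y,c}.$$

Condition on the seeds of $z$ and its ancestors. Fix a candidate set $\Pi(z)\in\mathcal P_z$ and candidate lists $(C_\ell)$ of size at most $16^h$ each. For a color $c$, sort the values $\varphi_{y,c}$ as $\alpha_1\ge\alpha_2\ge\cdots$. By the Cauchy–Schwarz inequality,
$$\mathbb E\max_yX_{u,y}\varphi_{y,c}=\sum_j2^{-j}\alpha_j\le\Big(\frac13\sum_j\alpha_j^2\Big)^{1/2}=\varphi_{z,c}.$$
So $\mathbb E\,Y_z$ is at most the contribution of $z$ to $\Psi_i$.

Changing one of the $Nk$ bits $X_{u,y}$ changes $Y_z$ by at most $\sum_ct_{y,c}\le16^hT_z/k$. McDiarmid's inequality gives
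$$\Pr[Y_z>\mathbb E\,Y_z+NT_z]\le\exp(-2Nk/2^{8h})\le\exp(-2\cdot4^hN).$$
There are at most $2T$ nodes, $2^{B'}$ candidate sets per node, and $(Q+1)^{16^hT}\le2^N$ systems of lists. Since $4^h\ge g^{40}$, a union bound over all of them leaves a negligible failure probability.

Outside this event, $\Psi_{i+1}\le\Psi_i+NT$ for every $i$ and every forecast from the families. Hence
$$\Psi_h\le\Psi_0+hNT=\Psi_0+hm/g^7=o(m).$$
This proves Theorem 1.3. ∎
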